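\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{introthm}{Theorem}
\theoremstyle{remark}
\newtheorem{recoll}[thm]{Recollection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\KM}{\mathrm{K}^{\mathrm{M}}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\ocal}{\mathcal{O}}
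\newcommand{\hcal}{\mathcal{H}}

\title{An exponential failure of the Lefschetz hyperplane theorem\\ for motivic cohomology with integral coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is no Lefschetz hyperplane theorem for unramified cohomology, or for integral motivic cohomology, in any range that is polynomial in the weight. We first construct smooth ample divisors of dimension $2^r-2$ on which a nonzero unramified class of degree $r$ vanishes, and we prove that this dimension is optimal for the universal product of $r$ classes of degree one modulo $2$. We then determine the bidegrees in which the torsion of higher Chow groups satisfies the Lefschetz theorem. Finally, for $i\geqslant 2$ a power of $2$, we find hyperplane sections of dimension $4i-2$ carrying cycles of codimension $i$ that do not come from the ambient variety. The integral weak Lefschetz conjecture for Chow groups therefore fails arbitrarily far below the middle dimension.
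\end{abstract}

\tableofcontents

\section*{Introduction}
Let $X$ be a smooth projective complex variety and let $Y\subseteq X$ be a smooth ample divisor of dimension $n$. By the Lefschetz hyperplane theorem, $X$ and $Y$ have the same singular cohomology in degrees less than $n$, with any coefficients. If $n\geqslant 3$, they also have the same Picard group. One expects that the other invariants built from algebraic cycles do not distinguish $X$ from $Y$ either, once $n$ is large compared with the codimension of the cycles. This paper is about how large $n$ has to be when the coefficients are the integers.
\newline

\textbf{The weak Lefschetz conjecture.}
Hartshorne asked in \cite{Har} whether the restriction map
\[\CH^i(X)\to\CH^i(Y)\]
is bijective when $2i<n$. With rational coefficients, this is predicted by the conjectures of Bloch and Beilinson and was studied by Nori \cite{Nor} and Paranjape \cite{Par}. The same conjectures predict that the map on higher Chow groups
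\[\CH^w(X,s)\to\CH^w(Y,s)\]
is rationally bijective when the cohomological degree $2w-s$ is less than $n$.

An integral statement has a rational part and a part with finite coefficients. For the \'etale topology, the second part reduces to the classical Lefschetz theorem. The passage to the Zariski topology is governed by the sheaves $\hcal^r(\Z/m)$ of Bloch and Ogus. The first case to understand is therefore that of unramified cohomology, that is, of the map
\[\HH^r_\nr(X,\Z/m)\to \HH^r_\nr(Y,\Z/m).\]
It is injective if $r=1$ and $n\geqslant 1$. It is also injective if $r=2$ and $n\geqslant 3$, by the Lefschetz theorems for $\HH^2$ and for the Picard group.
\newline

\textbf{Main results of this paper.}
A counterexample close to the middle dimension would leave room for an integral Lefschetz theorem in a smaller range, such as $n>2w+c$ or $n>cw$ for some constant $c$. Our aim is to rule out all these weaker statements for higher Chow groups: any valid lower bound on $n$ grows at least exponentially with $w$. For ordinary Chow groups, we rule out every linear bound of slope less than $4$.
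\newline

\textbf{Unramified cohomology.}
The bounds $1$ and $3$ above are the first two values of $2^r-1$, and no smaller bound works in any degree.

\begin{introthm}[Theorems \ref{thm:nr} and \ref{thm:sharp}]\label{intro:nr}
Let $m\geqslant 2$ and $r\geqslant 2$ be integers.
\begin{enumerate}
\item If $r\leqslant n\leqslant 2^r-2$, there are an abelian variety $X$ and a smooth very ample divisor $Y\subseteq X$ of dimension $n$ such that the kernel of
\[\HH^r_\nr(X,\Z/m)\to\HH^r_\nr(Y,\Z/m)\]
contains an element of order $m$.
\item Assume that $r\geqslant 3$. Let $X$ be a Godeaux--Serre variety for $(\Z/2)^r$ of dimension $n+1\geqslant 2^r-1$, and let $\alpha\in\HH^r_\nr(X,\Z/2)$ be the product of its $r$ tautological classes of degree one. Then $\alpha\neq 0$, and $\alpha$ vanishes on some smooth ample divisor if and only if $n=2^r-2$.
\end{enumerate}
\end{introthm}

Thus a hyperplane section of dimension $n$ can lose unramified cohomology in degree $\lceil\log_2(n+2)\rceil$. In every dimension $n\geqslant 2$, we also obtain a generically anisotropic quadratic bundle which becomes Zariski locally hyperbolic on a smooth ample divisor (Corollary \ref{cor:quadratic}).
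\newline

\textbf{Higher Chow groups.}
The next theorem gives the exact list of bidegrees in which torsion classes satisfy the Lefschetz theorem. In all the other bidegrees, it fails throughout a range whose length is exponential in $s$.

\begin{introthm}[Proposition \ref{prop:positive} and Theorem \ref{thm:higher}]\label{intro:higher}
Let $w,s\geqslant 0$ and put $j=2w-s$.
\begin{enumerate}
\item If $w\leqslant s+1$ and $j<n$, the map $\CH^w(X,s)_\tors\to\CH^w(Y,s)_\tors$ is always bijective.
\item If $w\geqslant s+2$ and
\[j<n\leqslant j+2^{s+3}-s-6,\]
then for every $m\geqslant 2$ there is a pair $Y\subseteq X$, with $Y$ very ample of dimension $n$, for which the cokernel of this map contains an element of order $m$.
\end{enumerate}
In particular, for every $w\geqslant 2$, the map $\CH^w(X,w-2)\to\CH^w(Y,w-2)$ need not be bijective when $n=2^{w+1}-2$.
\end{introthm}

\textbf{Chow groups.}
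For $s=0$, Theorem \ref{intro:higher} only reaches the dimensions $2w+1$ and $2w+2$. To go further, we use cohomological operations to turn the classes of Theorem \ref{intro:nr} into algebraic cycles.

\begin{introthm}[Theorem \ref{thm:chow} and Corollary \ref{cor:chow}]\label{intro:chow}
Assume either that $i\geqslant 2$ is a power of $2$ and $n=4i-2$, or that $2i<n<5i/2$. Then there are a smooth projective variety $X$ and a smooth very ample divisor $Y\subseteq X$ of dimension $n$ such that $\CH^i(X)\to\CH^i(Y)$ is not surjective, even modulo algebraic equivalence.
\end{introthm}

\textbf{The method and earlier work.}
Our basic divisor is a sum of $2^r$ powers. Given $r$ line bundles $P_1,\dots,P_r$ of order dividing $m$, and a sufficiently ample line bundle $L$, it has the equation
\[\sum_{I\subseteq\{1,\dots,r\}}s_I^m=0,\qquad s_I\in\HH^0\Big(X,L\otimes\bigotimes_{l\in I}P_l\Big).\]
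It can be chosen smooth as long as the $s_I$ have no common zero, and this allows the dimension to be exponential in $r$. At its generic point, the equation forces a symbol of length $r$ to vanish.

The relation in Milnor K-theory behind this is classical for $m=2$, where the equation is a Pfister form. For general $m$, it is due to Schreieder \cite{Sch}, who introduced Fermat--Pfister forms to study torsion orders of Fano hypersurfaces. The cycles of Theorem \ref{intro:chow} are global counterparts of the torsion cycles on Pfister quadrics over non-closed fields found by Karpenko \cite{Kar} and Rost \cite{Ros}. Producing such cycles by applying Milnor operations to a vanishing symbol is an idea of Voevodsky \cite{Voe03b}. To see that our classes are nontrivial on the ambient variety, we use the obstruction of Atiyah and Hirzebruch \cite{AH} and a variant of an argument of Gabber \cite[Appendix]{CT}.
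\newline

\textbf{What remains open.}
Our examples say nothing against the conjecture with rational coefficients. We also do not decide whether, for a \emph{fixed} weight, the integral statement holds in all sufficiently large dimensions. Theorems \ref{intro:nr} to \ref{intro:chow} are lower bounds for the dimension from which it could hold.

\section*{Notations and conventions}
Varieties are connected and defined over $\C$, and $\C(X)$ is the function field of $X$. We trivialise Tate twists by means of $2\pi\sqrt{-1}$ and of the corresponding roots of unity. If $A$ is an abelian group, $\HH^j(X,A)$ is singular cohomology. When $A$ is torsion, we identify it with \'etale cohomology. In that case, $\hcal^r(A)$ is the Zariski sheaf associated with $U\mapsto\HH^r(U,A)$, and $\HH^r_\nr(X,A)=\HH^0(X,\hcal^r(A))$.

For $X$ smooth, $\HH^{j,w}(X,A)$ is motivic cohomology of degree $j$ and weight $w$. We have
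\[\CH^w(X,s)=\HH^{2w-s,w}(X,\Z),\qquad \HH^{2w,w}(X,A)=\CH^w(X)\otimes A,\]
and $\HH^{j,w}(X,A)=0$ for $j>2w$; see \cite[Lecture 19]{MVW}. The cycle class map
\[\cl\colon\HH^{j,w}(X,A)\to\HH^j(X,A)\]
commutes with pullbacks, projective pushforwards, products and change of coefficients.

The \emph{Lefschetz theorem} refers to the following statement. If $Y$ is a smooth ample divisor of dimension $n$ in a smooth projective variety $X$, then $\HH^j(X,A)\to\HH^j(Y,A)$ is bijective for $j<n$ and injective for $j=n$.

\section{Preliminaries.}
\subsection{Lifting classes to motivic cohomology}

\begin{defi}
Let $X$ be a smooth variety. A class in $\HH^j(X,A)$ \emph{lifts to weight $w$} if it belongs to the image of $\HH^{j,w}(X,A)$. A class of degree $2w$ which lifts to weight $w$ is called \emph{algebraic}.
\end{defi}

\begin{recoll}\label{rec:BL}
Let $X$ be a smooth variety and let $A$ be $\Z/m$ or $\Q/\Z$. We use the following theorems.
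\begin{enumerate}
\item (Bloch--Ogus \cite{BO}.) The map $\HH^r_\nr(X,A)\to\HH^r(\C(X),A)$ is injective. Hence a class in $\HH^r(X,A)$ which vanishes at the generic point vanishes Zariski locally, and so vanishes at every point of $X$ with values in a field.
\item (Rost, Voevodsky \cite{Voe11}.) If $F$ is a field containing $\C$, then $\KM_r(F)/m\simeq\HH^r(F,\Z/m)$. It follows that $\HH^{r-1}(F,\Q/\Z)$ is divisible, and thus that $\HH^r(F,\Z/m)\to\HH^r(F,\Q/\Z)$ is injective.
\item (\cite{SV,GL,Voe11}.) The motivic complex $A(w)$ is the truncation $\tau^{\leqslant w}\mathrm{R}\epsilon_*A$, where $\epsilon$ is the map from the \'etale site of $X$ to its Zariski site. In particular, $\cl\colon\HH^{j,w}(X,A)\to\HH^j(X,A)$ is bijective for $j\leqslant w$.
\end{enumerate}
\end{recoll}

\begin{lem}\label{lem:generic}
Let $X$ be a smooth variety and let $A$ be $\Z/m$ or $\Q/\Z$. A class in $\HH^r(X,A)$ lifts to weight $r-1$ if and only if it vanishes in $\HH^r(\C(X),A)$.
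\end{lem}
\begin{proof}
Recollection \ref{rec:BL}(3) gives an exact sequence
\[\HH^{r,r-1}(X,A)\to\HH^r(X,A)\to\HH^0(X,\hcal^r(A)).\]
The last group embeds in $\HH^r(\C(X),A)$ by Recollection \ref{rec:BL}(1).
\end{proof}

The next lemma is the usual construction of Bloch's map \cite{Blo}, carried out for higher Chow groups. We refer to \cite{CTS} for much more on the underlying divisibility properties.

\begin{lem}\label{lem:bloch}
Let $X$ be a smooth projective variety and let $j\leqslant 2w$. There is a homomorphism
\[\lambda\colon\HH^{j,w}(X,\Z)_\tors\to\HH^{j-1}(X,\Q/\Z),\]
compatible with pullbacks, whose image is the group of classes that lift to weight $w$. It is bijective if $j\leqslant w+1$.
\end{lem}
\begin{proof}
We have the exact sequence
\[0\to\HH^{j-1,w}(X,\Z)\otimes\Q/\Z\to\HH^{j-1,w}(X,\Q/\Z)\to\HH^{j,w}(X,\Z)_\tors\to 0,\]
whose first term is the image of $\HH^{j-1,w}(X,\Q)$. The cycle class of an element of $\HH^{j-1,w}(X,\Q)$ lies in $F^w\cap\overline{F^w}$, where $F^\bullet$ is the Hodge filtration on $\HH^{j-1}(X,\C)$. This intersection is zero because $j-1<2w$. Hence $\cl$ kills the first term and induces a map $\lambda$ with the stated image. If $j-1\leqslant w$, then $\cl$ is bijective on the middle term. The first term is then zero and $\lambda$ is bijective.
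\end{proof}

\subsection{Milnor operations}

\begin{recoll}\label{rec:milnor}
The Milnor operation $Q_l$ on singular cohomology with coefficients in $\F_2$ is a derivation of degree $2^{l+1}-1$. It satisfies $Q_l(x)=x^{2^{l+1}}$ when $x$ has degree one. Voevodsky constructed in \cite{Voe03a} operations
\[Q_l\colon\HH^{j,w}(X,\F_2)\to\HH^{j+2^{l+1}-1,\,w+2^l-1}(X,\F_2),\]
which correspond to the topological ones under $\cl$; see \cite[Section 3.4]{Voe10}. Therefore, if a class $\gamma$ lifts to weight $w$, then $Q_l(\gamma)$ lifts to weight $w+2^l-1$. In particular, $Q_l$ kills algebraic classes, since $\HH^{2v+1,v}(X,\F_2)=0$ for all $v$.
\end{recoll}

\begin{lem}\label{lem:milnor}
Let $r\geqslant 3$. For a class $\alpha$ of degree $r$ with coefficients in $\F_2$, put
\[c(\alpha)=Q_{r-3}\cdots Q_1Q_0(\alpha).\]
This class has degree $2^{r-1}$, and the following hold.
\begin{enumerate}
\item If $X$ is a smooth variety and $\alpha\in\HH^r(X,\F_2)$ vanishes at the generic point, then $c(\alpha)$ is algebraic.
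\item In $\HH^*(B(\Z/2)^r,\F_2)=\F_2[x_1,\dots,x_r]$, the class $Q_{r-2}\,c(x_1\cdots x_r)$, of degree $2^r-1$, is not zero.
\end{enumerate}
\end{lem}
\begin{proof}
The degree of $c(\alpha)$ is $r+\sum_{l=0}^{r-3}(2^{l+1}-1)=2^{r-1}$. In the situation of (1), the class $\alpha$ lifts to weight $r-1$ by Lemma \ref{lem:generic}. Thus $c(\alpha)$ lifts to weight
\[r-1+\sum_{l=0}^{r-3}(2^l-1)=2^{r-2},\]
which is half of its degree.

For (2), each $Q_l$ is a derivation and so kills squares. This gives
\[Q_{r-2}\cdots Q_0(x_1\cdots x_r)=\sum_{\sigma\in\mathfrak{S}_r}x_{\sigma(1)}\,x_{\sigma(2)}^2\,x_{\sigma(3)}^4\cdots x_{\sigma(r)}^{2^{r-1}},\]
which is a sum of pairwise distinct monomials.
\end{proof}

\subsection{Fermat--Pfister forms}
The following relation is due to Schreieder \cite{Sch}. We include its short proof.

\begin{lem}\label{lem:FP}
Let $F$ be a field containing $\C$, let $m\geqslant 2$ and let $a_1,\dots,a_r\in F^\times$. Let $\sigma_r$ be the symbol $\{a_1,\dots,a_r\}$ in $\KM_r(F)/m$. For $y=(y_I)_{I\subseteq\{1,\dots,r\}}$ in $F^{2^r}$, put
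\[\Phi_r(y)=\sum_{I}\Big(\prod_{l\in I}a_l\Big)y_I^m.\]
\begin{enumerate}
\item If $\Phi_r(y)=0$ for some $y\neq 0$, then $\sigma_r=0$.
\item If $\Phi_r(y)\neq 0$, then $\sigma_r\cdot\{\Phi_r(y)\}=0$ in $\KM_{r+1}(F)/m$.
\end{enumerate}
\end{lem}
\begin{proof}
As $-1$ is an $m$-th power, we have $\{-1\}=0$ and $\{a,a\}=0$ modulo $m$. We prove both assertions by induction on $r$. They are clear for $r=0$, where $\Phi_0(y)=y^m$ and $\sigma_0=1$.

Let $r\geqslant 1$. We may assume that $\sigma_{r-1}\neq 0$. Write $y=(y',y'')$ and
\[\Phi_r(y)=u+a_rv,\qquad u=\Phi_{r-1}(y'),\quad v=\Phi_{r-1}(y'').\]
By induction, $u=0$ only if $y'=0$, and $\sigma_{r-1}\cdot\{u\}=0$ if $u\neq 0$. The same holds for $v$ and $y''$.

Suppose that $u+a_rv=0$ with $y\neq 0$. Then $u$ and $v$ are both nonzero and $a_r=-u/v$, so that $\sigma_r=\sigma_{r-1}\cdot\{u/v\}=0$. This proves (1).

Suppose now that $t=u+a_rv$ is not zero. If $v=0$ or $u=0$, then $t$ is $u$ or $a_rv$ respectively, and $\sigma_{r-1}\cdot\{a_r,t\}=0$. Otherwise, put $b=-a_rv/u$, so that $t=u(1-b)$. Then
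\[\sigma_{r-1}\cdot\{a_r,t\}=\sigma_{r-1}\cdot\{b,1-b\}=0.\qedhere\]
\end{proof}

\section{Unramified cohomology of ample divisors.}
\subsection{Complete intersections on which a symbol vanishes}

\begin{prop}\label{prop:kill}
Let $X$ be a smooth projective variety, let $m\geqslant 2$ and let $x_1,\dots,x_r\in\HH^1(X,\Z/m)$. Assume that $\dim X=e+k+1$ with
\[k\geqslant 0\qquad\text{and}\qquad 1\leqslant e\leqslant 2^r-2.\]
Then there are a very ample line bundle $H$ and sections $f_0,\dots,f_k$ of $H$ with the following properties.
\begin{enumerate}
\item Their common zero scheme $Z$ is a smooth variety of dimension $e$.
\item The product $x_1\cdots x_r$ vanishes in $\HH^r(\C(Z),\Z/m)$.
\end{enumerate}
\end{prop}
\begin{proof}
By Kummer theory, $x_l$ is given by a line bundle $P_l$ together with a trivialisation of $P_l^{\otimes m}$. For $I\subseteq\{1,\dots,r\}$, put $P_I=\bigotimes_{l\in I}P_l$. Choose a very ample line bundle $L$ such that all the $L\otimes P_I$ are globally generated, and put $H=L^{\otimes m}$. The trivialisations identify $(L\otimes P_I)^{\otimes m}$ with $H$.

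By Bertini's theorem, general sections $f_1,\dots,f_k$ of $H$ cut out a smooth variety $X'$ of dimension $e+1$. As $e+1<2^r$, general sections $s_I\in\HH^0(X,L\otimes P_I)$ have no common zero on $X'$: each new section lowers the dimension of the common zero locus of the previous ones. The sections $s_I^m$ of $H$ therefore span a linear system without base points on $X'$. By Bertini's theorem in characteristic zero, a general linear combination $f_0$ of them cuts out a smooth divisor $Z$ of $X'$. This divisor is ample and of positive dimension, hence connected. After rescaling the $s_I$, we may assume that
\[f_0=\sum_Is_I^m.\]

Let $F=\C(Z)$. Choose bases $t$ of $L|_F$ and $p_l$ of $P_l|_F$. The trivialisation sends $p_l^m$ to an element $a_l\in F^\times$, whose Kummer class is $x_l|_F$ up to sign. Write $s_I|_F=y_I\,t\prod_{l\in I}p_l$ with $y_I\in F$. The $y_I$ are not all zero, because the $s_I$ have no common zero on $Z$. The equation $f_0=0$ reads $\Phi_r(y)=0$. Lemma \ref{lem:FP} now gives $\{a_1,\dots,a_r\}=0$ modulo $m$, which proves (2).
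\end{proof}

\subsection{Powers of an elliptic curve}
Let $E$ be the complex elliptic curve with $j$-invariant $1/2$. The next lemma is a variant of a result of Gabber \cite[Appendix]{CT}.

\begin{lem}\label{lem:tate}
Let $m\geqslant 2$ and $N\geqslant r\geqslant 1$. There are classes $x_1,\dots,x_r\in\HH^1(E^N,\Z/m)$ whose product has order $m$ in $\HH^r(\C(E^N),\Z/m)$, and hence also in $\HH^r(\C(E^N),\Q/\Z)$.
\end{lem}
\begin{proof}
Choose an isomorphism of fields $\C\simeq\C_2$. This gives $\C$ a complete valuation $v$ with value group $\Q$, for which $E$ is a Tate curve $\mathbb{G}_m/q^\Z$. Thus $E(\Omega)=\Omega^\times/q^\Z$, functorially in the complete valued extension $\Omega$ of $\C_2$; see \cite[Chapter V]{Sil}. Let $q'$ be an $m$-th root of $q$. The isogeny
\[\mathbb{G}_m/q'^{\,\Z}\to\mathbb{G}_m/q^\Z,\qquad z\mapsto z^m,\]
is a $\mu_m$-torsor over $E$. Let $x\in\HH^1(E,\Z/m)$ be its class. The fibre of this torsor over the point defined by $z\in\Omega^\times$ is the torsor of $m$-th roots of $z$. Hence the value of $x$ at this point is the Kummer class of $z$. We let $x_l$ be the pullback of $x$ along the $l$-th projection of $E^N$.

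Extend $v$ to a monomial valuation on $\C_2(z_1,\dots,z_r)$ such that the real numbers $1,v(z_1),\dots,v(z_r)$ are linearly independent over $\Q$. Let $\Omega$ be the completion and let $\Gamma$ be its value group. The group $\Gamma/\Q$ is free with basis the $v(z_l)$. For $b\in\Omega\setminus\{0,1\}$, either one of $v(b)$ and $v(1-b)$ is zero, or they are equal. We thus have a homomorphism
\[\KM_r(\Omega)\to\textstyle\bigwedge^r(\Gamma/\Q)\simeq\Z,\qquad\{b_1,\dots,b_r\}\mapsto v(b_1)\wedge\dots\wedge v(b_r).\]
It sends $\{z_1,\dots,z_r\}$ to a generator. This symbol therefore has order $m$ in $\KM_r(\Omega)/m\simeq\HH^r(\Omega,\Z/m)$.

This symbol is the value of $x_1\cdots x_r$ at the point $(z_1,\dots,z_r,1,\dots,1)$ of $E^N(\Omega)$. By Recollection \ref{rec:BL}(1), the product has order $m$ at the generic point. The last assertion follows from Recollection \ref{rec:BL}(2).
\end{proof}

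\begin{thm}\label{thm:nr}
Let $m\geqslant 2$, $r\geqslant 2$ and $r\leqslant n\leqslant 2^r-2$. There is a smooth very ample divisor $Y\subseteq E^{n+1}$ such that the kernel of
\[\HH^r_\nr(E^{n+1},\Z/m)\to\HH^r_\nr(Y,\Z/m)\]
contains an element of order $m$.
\end{thm}
\begin{proof}
Take the classes $x_l$ of Lemma \ref{lem:tate}. Apply Proposition \ref{prop:kill} with $e=n$ and $k=0$, and put $Y=Z$. The image of $x_1\cdots x_r$ in $\HH^r_\nr(E^{n+1},\Z/m)$ has order $m$. Its restriction to $Y$ vanishes at the generic point, so it is zero by Recollection \ref{rec:BL}(1).
\end{proof}

\begin{cor}\label{cor:quadratic}
For every $n\geqslant 2$, there is a nondegenerate quadratic bundle on $E^{n+1}$ which is anisotropic at the generic point, and whose restriction to some smooth very ample divisor is Zariski locally hyperbolic.
\end{cor}
\begin{proof}
Take $m=2$ and $r=\lceil\log_2(n+2)\rceil$ in the previous proof. Consider the orthogonal sum of the line bundles $P_I$, with the forms given by the trivialisations of their squares. At every point it is a Pfister form $\Phi_r$. It is anisotropic at the generic point of $E^{n+1}$ by Lemmas \ref{lem:FP} and \ref{lem:tate}. At the generic point of $Y$ it is isotropic by construction, and an isotropic Pfister form is hyperbolic. Finally, by a theorem of Ojanguren \cite{Oja}, a quadratic space over a local ring of a smooth variety is hyperbolic if it is hyperbolic over the field of fractions.
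\end{proof}

\subsection{Godeaux--Serre varieties}

\begin{recoll}\label{rec:GS}
Let $G=(\Z/2)^r$. A \emph{Godeaux--Serre variety} for $G$ is a quotient $X=\widetilde{X}/G$, where $V$ is a linear representation of $G$ and $\widetilde{X}\subseteq\PP(V)$ is a smooth invariant complete intersection on which $G$ acts freely. Such varieties exist in every dimension $N\geqslant 3$; see \cite[Proposition 6.6]{AH} and its proof.

The map $\HH^j(BG,\F_2)\to\HH^j(X,\F_2)$ is injective for $j\leqslant N$. Indeed, the inclusion $\widetilde{X}\to\PP(V)$ is $N$-connected by the homotopy version of the Lefschetz theorem. So is the induced map from $X$ to the homotopy quotient of $\PP(V)$ by $G$. The latter is a projective bundle over $BG$, so its cohomology contains that of $BG$. The \emph{tautological classes} of $X$ are the images of $x_1,\dots,x_r\in\HH^1(BG,\F_2)$.
\end{recoll}

\begin{thm}\label{thm:sharp}
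Let $r\geqslant 3$ and let $X$ be a Godeaux--Serre variety for $(\Z/2)^r$ of dimension $N\geqslant 2^r-1$. Let $\alpha\in\HH^r(X,\F_2)$ be the product of the tautological classes.
\begin{enumerate}
\item The class $c(\alpha)\in\HH^{2^{r-1}}(X,\F_2)$ is not algebraic, and $\alpha$ is not zero at the generic point of $X$.
\item There is a smooth ample divisor $Y\subseteq X$ at whose generic point $\alpha$ vanishes if and only if $N=2^r-1$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{lem:milnor}(2) and Recollection \ref{rec:GS}, the class $Q_{r-2}\,c(\alpha)$ is not zero. Hence $c(\alpha)$ is not algebraic, by Recollection \ref{rec:milnor}. Lemma \ref{lem:milnor}(1) then shows that $\alpha$ is not zero at the generic point. This proves (1).

If $N=2^r-1$, the divisor is given by Proposition \ref{prop:kill} with $k=0$. If $N>2^r-1$, any smooth ample divisor $Y$ has dimension at least $2^r-1$, which is the degree of $Q_{r-2}\,c(\alpha)$. By the Lefschetz theorem, this class remains nonzero on $Y$. The proof of (1) then applies to $\alpha|_Y$.
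\end{proof}

\section{Chow groups and higher Chow groups.}
\subsection{From complete intersections to divisors}
To reach all weights, we use the classical Cayley trick.

\begin{constr}\label{constr:cayley}
Let $B$ be a smooth projective variety of dimension $e+k+1$ and let $H$ be a very ample line bundle on $B$. Let $f_0,\dots,f_k$ be sections of $H$ whose common zero scheme $Z$ is smooth of dimension $e$. Put
\[X=B\times\PP^k,\qquad Y=\{u_0f_0+\dots+u_kf_k=0\}\subseteq X,\]
where the $u_l$ are the coordinates of $\PP^k$. Then $Y$ is a very ample divisor of dimension $e+2k$. Above $B\setminus Z$, it is smooth because its equation is a nonzero linear form in $u$. Above $Z$, it is smooth because the $df_l$ are linearly independent.

Let $p\colon X\to B$ be the projection, and put $h=p^*c_1(H)$ and $\xi=c_1(\ocal_{\PP^k}(1))$. For $\gamma\in\HH^d(B,A)$, we define
\[\widetilde{\gamma}=p^*\gamma\cdot\sum_{l=0}^k(-\xi)^lh^{k-l}\ \in\HH^{d+2k}(X,A).\]
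For $k=0$, we simply have $X=B$, $Y=Z$ and $\widetilde{\gamma}=\gamma$.
\end{constr}

\begin{lem}\label{lem:cayley}
In the situation of Construction \ref{constr:cayley}, let $w\geqslant 0$.
\begin{enumerate}
\item If $\gamma|_Z$ lifts to weight $w$, then $\widetilde{\gamma}|_Y$ lifts to weight $w+k$.
\item If $\widetilde{\gamma}$ lifts to weight $w+k$, then $\gamma$ lifts to weight $w$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $K$ be the kernel of $(u_0,\dots,u_k)\colon\ocal^{k+1}\to\ocal(1)$ on $\PP^k$. It is a vector bundle of rank $k$, with total Chern class $(1+\xi)^{-1}$. On $Y$, the tuple $(f_0,\dots,f_k)$ is a section of $H\boxtimes K$. Its zero scheme is $Z\times\PP^k$, which is smooth of codimension $k$ in $Y$. The class of $Z\times\PP^k$ in $Y$ is therefore the restriction of
\[c_k(H\boxtimes K)=\sum_{l=0}^k(-\xi)^lh^{k-l}.\]
Let $\iota\colon Z\times\PP^k\to Y$ be the inclusion and let $\pi\colon Z\times\PP^k\to Z$ be the projection. The projection formula gives
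\[\widetilde{\gamma}|_Y=\iota_*\pi^*(\gamma|_Z).\]
As $\iota_*$ raises weights by $k$, this proves (1). Assertion (2) follows from the formula $p_*\widetilde{\gamma}=(-1)^k\gamma$, since $p_*$ lowers weights by $k$.
\end{proof}

\subsection{Torsion in higher Chow groups}

\begin{prop}\label{prop:positive}
Let $Y$ be a smooth ample divisor of dimension $n$ in a smooth projective variety $X$. Let $w,s\geqslant 0$ satisfy $w\leqslant s+1$ and $2w-s<n$. Then the map $\CH^w(X,s)_\tors\to\CH^w(Y,s)_\tors$ is bijective.
\end{prop}
\begin{proof}
Put $j=2w-s$, so that $j\leqslant w+1$. Lemma \ref{lem:bloch} identifies the map with $\HH^{j-1}(X,\Q/\Z)\to\HH^{j-1}(Y,\Q/\Z)$, to which the Lefschetz theorem applies.
\end{proof}

\begin{thm}\label{thm:higher}
Let $m\geqslant 2$, $s\geqslant 0$ and $w\geqslant s+2$. Put $j=2w-s$ and assume that
\[j<n\leqslant j+2^{s+3}-s-6.\]
There are a smooth projective variety $X$ and a smooth very ample divisor $Y\subseteq X$ of dimension $n$ such that the cokernel of
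\[\CH^w(X,s)_\tors\to\CH^w(Y,s)_\tors\]
contains an element of order $m$. In particular, $\CH^w(X,s)\to\CH^w(Y,s)$ is not bijective.
\end{thm}
\begin{proof}
Put $r=s+3$, $k=w-s-2$ and $e=n-2k$. Then
\[w=r-1+k,\qquad j-1=r+2k,\]
and the assumption on $n$ reads $r+2\leqslant e\leqslant 2^r-2$.

Let $B=E^{e+k+1}$. Take the classes $x_1,\dots,x_r$ of Lemma \ref{lem:tate}, and let $\gamma$ be the image of their product in $\HH^r(B,\Q/\Z)$. Proposition \ref{prop:kill} provides a smooth complete intersection $Z\subseteq B$ of dimension $e$ at whose generic point $\gamma$ vanishes. Construction \ref{constr:cayley} turns it into a smooth very ample divisor $Y\subseteq X=B\times\PP^k$ of dimension $n$.

By Lemma \ref{lem:generic}, the class $\gamma|_Z$ lifts to weight $r-1$. By Lemma \ref{lem:cayley}(1), the class $\widetilde{\gamma}|_Y\in\HH^{j-1}(Y,\Q/\Z)$ lifts to weight $w$. Lemma \ref{lem:bloch} then gives a torsion element $y\in\CH^w(Y,s)$ with $\lambda(y)=\widetilde{\gamma}|_Y$.

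Let $a$ be an integer such that $ay$ is the restriction of a torsion element $z\in\CH^w(X,s)$. Then $a\widetilde{\gamma}$ and $\lambda(z)$ have the same restriction to $Y$, so they are equal by the Lefschetz theorem. Thus $a\widetilde{\gamma}$ lifts to weight $w$. By Lemma \ref{lem:cayley}(2), the class $a\gamma$ lifts to weight $r-1$, and by Lemma \ref{lem:generic} it vanishes at the generic point of $B$. Lemma \ref{lem:tate} now shows that $m$ divides $a$.

The order of $y$ in the cokernel is therefore finite and divisible by $m$. A suitable multiple of $y$ has order exactly $m$ in the cokernel.
\end{proof}

\subsection{Algebraic cycles far below the middle dimension}

\begin{thm}\label{thm:chow}
Let $r\geqslant 3$, and let $\delta$ and $i$ be integers such that
\[1\leqslant\delta\leqslant 2^{r-1}-2\qquad\text{and}\qquad i\geqslant 3\cdot 2^{r-2}-2-\delta.\]
There are a smooth projective variety $X$, a smooth very ample divisor $Y\subseteq X$ of dimension $2i+\delta$, and a cycle of codimension $i$ on $Y$ whose class in $\HH^{2i}(Y,\F_2)$ is not the restriction of an algebraic class on $X$. In particular, $\CH^i(X)\to\CH^i(Y)$ is not surjective, even modulo algebraic equivalence.
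\end{thm}
\begin{proof}
Put $e=2^{r-1}+\delta$ and $k=i-2^{r-2}$. The assumptions give
\[e\leqslant 2^r-2\qquad\text{and}\qquad k\geqslant 2^r-2-e\geqslant 0.\]
Let $B$ be a Godeaux--Serre variety for $(\Z/2)^r$ of dimension $e+k+1\geqslant 2^r-1$. Let $\alpha$ be the product of its tautological classes and put $\gamma=c(\alpha)$. By Theorem \ref{thm:sharp}(1), the class $\gamma$ is not algebraic.

Proposition \ref{prop:kill} provides a smooth complete intersection $Z\subseteq B$ of dimension $e$ at whose generic point $\alpha$ vanishes. By Lemma \ref{lem:milnor}(1), the class $\gamma|_Z=c(\alpha|_Z)$ is algebraic.

Let $Y\subseteq X$ be given by Construction \ref{constr:cayley}. The dimension of $Y$ is $e+2k=2i+\delta$, and the degree of $\widetilde{\gamma}$ is $2^{r-1}+2k=2i$. By Lemma \ref{lem:cayley}, the class $\widetilde{\gamma}|_Y$ is algebraic and the class $\widetilde{\gamma}$ is not. By the Lefschetz theorem, $\widetilde{\gamma}$ is the only class on $X$ which restricts to $\widetilde{\gamma}|_Y$. Any cycle on $Y$ with class $\widetilde{\gamma}|_Y$ therefore has the required property. The last assertion holds because the cycle class map factors through algebraic equivalence.
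\end{proof}

\begin{cor}\label{cor:chow}
There is a pair $Y\subseteq X$ as in Theorem \ref{thm:chow}, with $\dim Y=n$, in each of the following cases.
\begin{enumerate}
\item The integer $i\geqslant 2$ is a power of $2$, and $n=4i-2$.
\item We have $2i<n<5i/2$.
\end{enumerate}
In particular, there are no real constants $a<4$ and $b$ such that $\CH^i(X)\to\CH^i(Y)$ is surjective for all $i$ and all smooth ample divisors $Y\subseteq X$ of dimension greater than $ai+b$.
\end{cor}
\begin{proof}
For (1), write $i=2^{r-2}$ and take $\delta=2^{r-1}-2$.

For (2), put $\delta=n-2i$, so that $\delta\geqslant 1$ and $i\geqslant 2\delta+1$. Let $r\geqslant 3$ be the smallest integer such that $\delta\leqslant 2^{r-1}-2$. Then $2^{r-2}\leqslant\delta+1$, and hence
\[3\cdot 2^{r-2}-2-\delta\leqslant 2\delta+1\leqslant i.\]
Thus Theorem \ref{thm:chow} applies. The last assertion follows from (1) by taking $i$ large.
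\end{proof}

\end{document}
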